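\documentclass[12pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\bA}{\mathbf{A}}\newcommand{\bB}{\mathbf{B}}\newcommand{\bC}{\mathbf{C}}
\newcommand{\bI}{\mathbf{I}}\newcommand{\bS}{\mathbf{S}}\newcommand{\bT}{\mathbf{T}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\fa}{\mathfrak{a}}\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fX}{\mathfrak{X}}\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\pr}{\operatorname{pr}}\newcommand{\dom}{\operatorname{dom}}
\newcommand{\lev}{\operatorname{lev}}\newcommand{\supp}{\operatorname{supp}}

\title{\bf Optimal Robust Satisfiability and Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study almost satisfiable instances of constraint satisfaction problems
(CSPs) and promise CSPs (PCSPs). For every finite template of bounded width we
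give a deterministic polynomial-time algorithm which, on an instance where all
but an $\epsilon$-fraction of the constraints can be satisfied, violates an
$O(1/\log(1/\epsilon))$-fraction of the relaxed constraints. Under the Unique
Games Conjecture this rate is optimal, already for Horn 3-SAT. For CSPs, the
bound removes the factor $\log\log(1/\epsilon)$ from the theorem of Barto and
Kozik, answering their question, and it improves their deterministic bound
quadratically. For PCSPs, we know of no earlier robust algorithm, with any
rate, that covers all templates of bounded width. The proof uses no universal
algebra. Following an idea of Atserias and Dalmau, we extract the rounding
rule from a random instance that is sparse enough to be locally consistent,
and rich enough to force coincidences in each of its solutions.
\end{abstract}

\section{Introduction}

An instance of the constraint satisfaction problem is a list of constraints on
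variables that range over a finite domain. In the formulation of Feder and
Vardi~\cite{FV}, the allowed relations form a structure $\bS$, the
\emph{template}, and the solutions of an instance $\bI$ are the homomorphisms
from $\bI$ to $\bS$. The template has \emph{bounded width} if checking the
consistency of partial solutions of some fixed size decides whether a solution
exists. Horn 3-SAT and 2-SAT are the standard examples.

An algorithm is \emph{robust} if it almost satisfies every almost satisfiable
instance. More precisely, it has \emph{loss} $g$ if it violates at most a
$g(\epsilon)$-fraction of the constraints whenever some assignment violates at
most an $\epsilon$-fraction, and it is robust if $g(\epsilon)\to0$ as
$\epsilon\to0$. Zwick~\cite{Zwick} found robust algorithms for 2-SAT and Horn
SAT. Guruswami and Zhou~\cite{GZ} showed, under the Unique Games Conjecture
(UGC), that Horn 3-SAT requires loss $\Omega(1/\log(1/\epsilon))$. They
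conjectured that every CSP of bounded width has a robust algorithm. No other
CSP has one unless $\mathrm{P}=\mathrm{NP}$~\cite{DK}.

The conjecture was proved for width one by Kun et al.~\cite{KOTYZ} and by
Dalmau and Krokhin~\cite{DK}, and in general by Barto and Kozik~\cite{BK}.
The randomized and the deterministic algorithm of Barto and Kozik have losses
\[
O\Big(\frac{\log\log(1/\epsilon)}{\log(1/\epsilon)}\Big)
\qquad\text{and}\qquad
O\Big(\frac{\log\log(1/\epsilon)}{\sqrt{\log(1/\epsilon)}}\Big),
\]
respectively. They asked whether the factor $\log\log(1/\epsilon)$ can be
removed.

The same questions arise for promise CSPs~\cite{BBKO}. Here the template is a
pair $(\bS,\bT)$ with a homomorphism from $\bS$ to $\bT$, so each constraint
has a strong and a weak reading. The robust problem is the following.

\begin{quote}
\emph{Robust variant of $\mathrm{PCSP}(\bS,\bT)$}: Given an instance for which
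some assignment into $\bS$ violates at most an $\epsilon$-fraction of the
constraints, find an assignment into $\bT$ that violates at most a
$g(\epsilon)$-fraction.
\end{quote}

Its study was begun by Brakensiek, Guruswami and Sandeep~\cite{BGS} and
continued in~\cite{BCGPZ}. These works give robust algorithms for templates
with particular families of polymorphisms, such as majority and alternating
threshold. The Barto--Kozik proof does not transfer to PCSPs, because it
composes polymorphisms, and polymorphisms from $\bS$ to $\bT$ cannot be
composed. For a finite template, consider the following statements:
\begin{enumerate}\itemsep=0pt
\item[(a)] $(\bS,\bT)$ has bounded width,
\item[(b)] $(\bS,\bT)$ has a deterministic polynomial-time robust algorithm
with loss $O(1/\log(1/\epsilon))$.
\end{enumerate}

\begin{center}
\textbf{Main Result}: (a) $\Longrightarrow$ (b).
\end{center}

Taking $\bS=\bT$ answers the question of Barto and Kozik. The hidden constant
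depends on the size of $\bS$ and on the arity, but not on $\bT$. Under the UGC
some dependence on the arity is unavoidable~\cite{PEM}.

The proof has two halves. The first turns bounded width into a rounding rule.
We show that one can assign an element of $\bT$ to each linear order on the
subsets of a set of candidate values, in such a way that compatible orders
satisfy the weak constraints.

The idea for this half comes from Atserias and Dalmau~\cite{AD}, who used it
to show that a PCSP of bounded width has weak near unanimity polymorphisms.
They sample an instance that is dense enough for every solution to contain a
prescribed coincidence. The instance is also sparse enough to be locally
consistent, because its small pieces have \emph{boundaries} to which solutions
extend. Bounded width provides a solution, and hence the coincidence. Their
argument, like its extension in~\cite{CZ}, needs long paths of constraints to
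lose all information about their endpoints. Our constraints can carry partial
information along paths of any length, so sparse hypergraphs do not suffice.
We use graphs without short induced cycles instead. The variables sit on
cliques, and the boundaries are simplicial vertices. We obtain these graphs by
a random choice inside Otto's acyclic groups~\cite{Otto}. The closest earlier
statement that we know is the girth Ramsey theorem of Reiher and
R\"odl~\cite{RR}, which concerns colorings of edges. We do not use it.

The second half produces the orders from a semidefinite program (SDP). We take
three devices from Barto and Kozik~\cite{BK}: a random scale below which
probabilities are ignored, a comparison of sets by the norms of their vectors,
and random projections to tell vectors apart. They fix in advance a gap around
the chosen scale, and discard the constraints that have a probability inside
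it. We fix no gap. A constraint whose gap happens to span $w$ scales is lost
with probability roughly $1/w^2$, and this is summable in $w$.

\section{Preliminaries}

We write $[n]$ for $\{1,\ldots,n\}$.

\paragraph{Structures and templates}
All structures are finite and have a fixed finite signature, with arities
between $1$ and $r$. We write $\bA\to\bB$ if there is a homomorphism from
$\bA$ to $\bB$. A \emph{template} is a pair $(\bS,\bT)$ of non-empty
structures with $\bS\to\bT$. Throughout, $p=|S|$. We view the tuples
$(x_1,\ldots,x_s)\in R^{\bI}$ of an instance $\bI$ as its \emph{constraints}.
When we count violated constraints, we allow them to be repeated.

\paragraph{Rankings}
A \emph{ranking} of a finite set $X$ is a pair $\omega=(Z,<)$, where $Z$ is a
non-empty subset of $X$ and $<$ is a linear order on the subsets of $Z$ such
that $E\subsetneq F$ implies $E<F$. For a map $\pi:X\to Y$, the \emph{image}
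$\pi\omega$ is the ranking $(\pi(Z),<')$ of $Y$ in which
\[
E<'F \quad\text{if and only if}\quad \pi^{-1}(E)\cap Z<\pi^{-1}(F)\cap Z .
\]
Let $\bW(\bS)$ be the finite structure whose elements are the rankings of $S$
and whose relations are
\[
R^{\bW(\bS)}=\{(\pr_1\omega,\ldots,\pr_s\omega)\mid
\omega\text{ is a ranking of }R^{\bS}\},
\]
where $s$ is the arity of $R$ and $\pr_i$ is the $i$-th projection. This is a
free structure in the sense of~\cite{BBKO}.

\paragraph{Ramsey classes}
In the next statement, structures may also have partial functions.
Substructures are closed under these functions, and embeddings preserve them
and their domains. The \emph{free amalgam} of two structures over a common,
possibly empty, substructure is their union, with no further tuples or
function values. The relational case is due to Ne\v{s}et\v{r}il and R\"odl.

\begin{theorem}[{\cite[Theorem 1.3]{EHN}}]\label{th:ehn}
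Let $\mathcal K$ be a class of finite structures closed under isomorphisms,
substructures and free amalgams. Let $\bA_1,\ldots,\bA_t,\bB$ be linearly
ordered members of $\mathcal K$, and let $q\ge1$. There is a linearly ordered
$\bC\in\mathcal K$ with the following property. If, for each $i$, the ordered
embeddings of $\bA_i$ into $\bC$ are colored with $q$ colors, then there is an
ordered copy of $\bB$ in $\bC$ inside which each of the $t$ colorings is
constant.
\end{theorem}

\noindent The cited theorem is the case $t=1$. The general case follows by
iterating it.

\paragraph{Acyclic groups}
Let $G$ be a group generated by a set $\Sigma$ of involutions. For
$\alpha\subseteq\Sigma$, let $G[\alpha]$ be the subgroup generated by
$\alpha$. A \emph{coset cycle} of length $n\ge2$ is a sequence
$(g_i,\alpha_i)_{i\in\mathbb Z_n}$ such that, for all $i$,
\[
g_{i+1}\in g_iG[\alpha_i]
\qquad\text{and}\qquad
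g_iG[\alpha_{i-1}\cap\alpha_i]\cap g_{i+1}G[\alpha_i\cap\alpha_{i+1}]=\emptyset .
\]

\begin{theorem}[{\cite{Otto}; see also \cite[Lemma 3.3]{CO}}]\label{th:otto}
For every finite set $\Sigma$ and every $N\ge2$ there is a finite group $G$,
generated by the elements of $\Sigma$ as distinct non-trivial involutions,
that has no coset cycle of length at most $N$.
\end{theorem}

\noindent In such a group,
\begin{equation}\label{eq:two}
G[\alpha]\cap G[\beta]=G[\alpha\cap\beta],
\end{equation}
since an element $g$ of the left-hand side that is not in the right-hand side
would give the coset cycle $(1,\alpha),(g,\beta)$.

\section{Relaxations for (P)CSP}

\subsection{Local consistency}

A \emph{$k$-strategy} on $\bI$ and $\bS$ is a non-empty family of partial
homomorphisms from $\bI$ to $\bS$ with two properties. It is closed under
restrictions. Each member with fewer than $k$ elements in its domain can be
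extended, within the family, to any one further element. We write
$\bI\le_k\bS$ if a $k$-strategy exists. As in~\cite{AD}, the template
$(\bS,\bT)$ has \emph{width $k$} if $\bI\le_k\bS$ implies $\bI\to\bT$ for all
$\bI$. It has \emph{bounded width} if it has width $k$ for some $k$.

\subsection{Semidefinite programming}\label{sec:sdp}

The \emph{basic SDP}~\cite{Rag} has a vector $v_{x,a}$ for each variable $x$
and each $a\in S$. For each constraint $C$, say $(x_1,\ldots,x_s)\in R^{\bI}$,
it has a probability distribution $\mu_C$ on $S^s$. It requires
\begin{equation}\label{eq:sdp}
\langle v_{x_i,a},v_{x_{i'},b}\rangle=\mu_C\{t\mid t(i)=a,\ t(i')=b\}
\end{equation}
for all $i,i'\in[s]$ and $a,b\in S$. Its \emph{cost} is the average over $C$
of $\mu_C(S^s\setminus R^{\bS})$. An assignment into $\bS$ that violates an
$\epsilon$-fraction of the constraints gives a solution of cost $\epsilon$.

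We use the standard fact that the program can be solved approximately in time
polynomial in its size and in $\log(1/\epsilon)$. This gives rational vectors
and distributions that satisfy~\eqref{eq:sdp} up to an additive error
$\epsilon$, with cost at most the optimum plus $\epsilon$.

\section{Main result and applications}

\subsection{Rounding rules from bounded width}

The first half of the argument is the following theorem, which we prove in
Section~\ref{sec:proof}.

\begin{theorem}\label{th:rule}
If $(\bS,\bT)$ has bounded width, then $\bW(\bS)\to\bT$.
\end{theorem}

The second half, proved in Section~\ref{sec:round}, holds for every $\bS$.

\begin{theorem}\label{th:round}
There is a constant $\kappa_0=\kappa_0(p,r)$ and a deterministic algorithm
with the following property. Given an integer $L\ge1$ and an instance whose
basic SDP has optimum at most $16^{-L}$, the algorithm finds an assignment
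into $\bW(\bS)$ that violates at most a $(\kappa_0/L)$-fraction of the
constraints. Its running time is polynomial in $L$ and the size of the
instance.
\end{theorem}

\subsection{Robust satisfiability}

\begin{theorem}\label{th:main}
Let $(\bS,\bT)$ have bounded width. There is a constant $\kappa=\kappa(p,r)$
and a deterministic polynomial-time algorithm with the following property. If
some assignment into $\bS$ violates at most an $\epsilon$-fraction of the
constraints of the input, where $0\le\epsilon<1$, then the algorithm returns
an assignment into $\bT$ that violates at most a
$(\kappa/\log_2(1/\epsilon))$-fraction, and none if $\epsilon=0$. The
algorithm is not given $\epsilon$.
\end{theorem}

\begin{proof}
Fix a homomorphism from $\bW(\bS)$ to $\bT$, using Theorem~\ref{th:rule}. It
is a table of constant size. Let $M$ be the number of constraints, and let
$L^*=\lfloor\kappa_0M\rfloor+1$. Run the algorithm of Theorem~\ref{th:round}
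for each $L\in[L^*]$, apply the table to each output, and return the best
result.

If $\epsilon\le16^{-L^*}$, then the run with $L=L^*$ violates fewer than one
constraint. If $16^{-L^*}<\epsilon\le1/16$, then the run with
$L=\lfloor\log_{16}(1/\epsilon)\rfloor\ge\log_2(1/\epsilon)/8$ violates at
most an $(8\kappa_0/\log_2(1/\epsilon))$-fraction. If $\epsilon>1/16$, the
claim is trivial for $\kappa\ge4$. Take $\kappa=\max\{8\kappa_0,4\}$.
\end{proof}

Horn 3-SAT has bounded width. By~\cite{GZ}, assuming the UGC and
$\mathrm P\ne\mathrm{NP}$, the loss in Theorem~\ref{th:main} therefore cannot
be improved by more than a constant factor. The proof used only the optimum of
the SDP, so it also gives the following.

\begin{corollary}
The basic SDP decides every PCSP of bounded width. That is, if $(\bS,\bT)$ has
bounded width and the program for $\bI$ has optimum zero, then $\bI\to\bT$.
\end{corollary}

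\section{Proof of Theorem~\ref{th:rule}}\label{sec:proof}

The proof has five parts. The first builds an instance each of whose solutions
in $\bT$ yields a homomorphism from $\bW(\bS)$ to $\bT$. This instance need
not be locally consistent. The second part builds a random graph that is both
rich and sparse. In the third part we spread the instance over the graph, and
use richness to show that its solutions remain as useful as before. In the
fourth we use sparsity to show that the new instance is locally consistent.
The fifth part fixes the parameters.

\subsection{Setting the stage}

A \emph{complex} $\fX$ is a finite family of finite Boolean algebras, its
\emph{blocks}, that satisfies two conditions. All blocks have the same $0$ and
the same $1$, with $0\ne1$. The intersection of any two blocks is a subalgebra
of both, on which their operations agree. The elements of the blocks are
called \emph{events}. The complex has \emph{height at most $h$} if there is a
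map $\lev$ from events to $[h]$ such that $\lev(E)<\lev(F)$ whenever $E$ is
strictly below $F$ in some block.

Let $X$ be a finite set. An \emph{$X$-partition} in a Boolean algebra $\fa$ is
a family $(y_t)_{t\in X}$ of pairwise disjoint elements, possibly zero, whose
join is $1$. Let $\bS[\fa]$ be the structure whose elements are the
$S$-partitions in $\fa$. For each symbol $R$ and each $R^{\bS}$-partition $y$
in $\fa$, its relation $R$ contains the tuple $(\pr_1y,\ldots,\pr_sy)$, where
\[
(\pr_iy)_a=\bigvee\{y_t\mid t\in R^{\bS},\ t(i)=a\}.
\]
The instance $\bI(\fX)$ is the union of the structures $\bS[\fa]$ over the
blocks $\fa$ of $\fX$.

\begin{lemma}\label{le:base}
There is a complex $\fX$ of finite height such that $\bI(\fX)\to\bT$ implies
$\bW(\bS)\to\bT$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the class of all finite structures with a partial binary
function $\wedge$ and a partial unary function $\neg$. For a ranking
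$\omega=(Z,<)$, let $\bB(\omega)$ be the power set of $Z$ with intersection,
complement and the order $<$. Let $\bB$ be the disjoint union of the
$\bB(\omega)$, where $\omega$ ranges over the rankings of $S$ and of all the
relations $R^{\bS}$. Order it by concatenation. Apply Theorem~\ref{th:ehn},
with $|T|$ colors, to $\bB$ and the list of all $\bB(\eta)$ with $\eta$ a
ranking of $S$. Call the resulting structure $\bC$.

Take as blocks all the ordered copies of these $\bB(\omega)$ in $\bC$. Their
operations are those of $\bC$. Hence two blocks are disjoint or meet in a
common subalgebra, and in the second case they have the same $0$ and the same
$1$. Identifying all the zeros, and all the ones, gives a complex $\fX$. To
define $\lev$, list the events other than $0$ and $1$ in the order of $\bC$,
and put $0$ first and $1$ last.

Let $f:\bI(\fX)\to\bT$. For a ranking $\eta=(Z,<)$ of $S$ and an embedding $e$
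of $\bB(\eta)$ into $\bC$, let $x^e$ be the $S$-partition with
$x^e_a=e(\{a\}\cap Z)$. Color $e$ by $f(x^e)$. Choose an embedding $\phi$ of
$\bB$ into $\bC$ inside whose image the coloring for each $\eta$ has a
constant value $g(\eta)$.

We check that $g$ is a homomorphism from $\bW(\bS)$ to $\bT$. Let
$\omega=(Z,<)$ be a ranking of $R^{\bS}$, and restrict $\phi$ to the component
$\bB(\omega)$. The map $e_i(E)=\phi(\pr_i^{-1}(E)\cap Z)$ is an ordered
embedding of $\bB(\pr_i\omega)$ into the image of $\phi$. Moreover
$x^{e_i}=\pr_iy$ for the $R^{\bS}$-partition $y_t=\phi(\{t\}\cap Z)$. Hence
$(g(\pr_1\omega),\ldots,g(\pr_s\omega))=(f(\pr_1y),\ldots,f(\pr_sy))$ belongs
to $R^{\bT}$.
\end{proof}

\subsection{Probabilistic construction}

Fix $m\ge3$. A \emph{typed graph} is a finite graph whose vertices have types
in $[m]$, in which adjacent vertices have different types, and which has no
clique of size $m$. Its cliques of size $m-2$ are called \emph{ridges}. For a
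clique $F$, let $F-j$ be $F$ without its vertex of type $j$.

A typed graph is \emph{$q$-rich} if, for every $q$-coloring $c$ of its ridges,
there are cliques $F_1,\ldots,F_m$ such that $F_i$ has set of types
$[m]\setminus\{i\}$ and
\begin{equation}\label{eq:rich}
c(F_i-j)=c(F_j-i)\qquad\text{for all } i\ne j.
\end{equation}
Informally, the colors cannot reveal that the $F_i$ are not the faces of one
clique of size $m$. We call an induced cycle \emph{short} if its length is
between $4$ and $N$.

\begin{lemma}\label{le:graph}
For all $m\ge3$, $q\ge1$ and $N\ge4$ there is a $q$-rich typed graph with no
short induced cycle.
\end{lemma}

We remove the short induced cycles in stages. The next lemma is one stage.

\begin{lemma}\label{le:split}
Let $\Gamma$ be a $q$-rich typed graph. Let $A$ and $B$ be disjoint sets of
vertices, each contained in one type, with no edge between them. There is a
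$q$-rich typed graph $\Gamma'$ with a type-preserving homomorphism to $\Gamma$
that maps each short induced cycle isomorphically onto an induced cycle that
misses $A$ or misses $B$.
\end{lemma}

\begin{proof}
Let $\mathcal R$ be the set of ridges of $\Gamma$ that miss $A\cup B$, and let
$\rho=|\mathcal R|$. A rich graph has ridges that omit any two given types, so
$\rho\ge1$. Set $D=2\rho q^{\rho+1}$ and $\Sigma=\mathcal R\times[D]$, and
take $G$ from Theorem~\ref{th:otto}. For a vertex $v$ of $\Gamma$, let
\[
\alpha_v=\{(Q,d)\in\Sigma\mid v\in Q\}
\qquad\text{and}\qquad
\iota_g(v)=(v,gG[\alpha_v])\quad\text{for } g\in G.
\]
Let $\Delta$ be the union of the copies $\iota_g(\Gamma)$. The first
coordinate is a homomorphism from $\Delta$ to $\Gamma$. Thus $\Delta$ is a
typed graph, and each copy is an induced subgraph of it.

For $v\in A\cup B$ we have $\alpha_v=\emptyset$, so $\iota_g(v)$ lies in the
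copy $g$ only. Choose $s(g)\in\{A,B\}$ uniformly and independently for each
$g\in G$. Obtain $\Gamma'$ from $\Delta$ by deleting all the sets
$\iota_g(s(g))$.

\emph{Richness.} Let $\Omega=\{\iota_g(Q)\mid g\in G,\ Q\in\mathcal R\}$. For
fixed $Q$, the ridge $\iota_g(Q)$ depends only on the left coset of $g$ modulo
$G[\{Q\}\times[D]]$. Therefore $|\Omega|\le\rho|G|/D$, and $\Omega$ has at
most $2^{|G|/(2q^\rho)}$ colorings with $q$ colors.

Fix one such coloring $c$. Call the map $Q\mapsto c(\iota_g(Q))$ on
$\mathcal R$ the \emph{pattern} of $g$. Some pattern is shared by at least
$|G|/q^\rho$ elements of $G$. The probability that $s$ is constant on these is
at most $2^{1-|G|/q^\rho}$. Since $|G|>D\ge2q^\rho$, the union bound gives a
choice of $s$ with the following property. For every $q$-coloring of $\Omega$
there are $g,g'$ with the same pattern such that $s(g)=A$ and $s(g')=B$. Fix
this choice.

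Now let $c$ be a $q$-coloring of the ridges of $\Gamma'$, which include
$\Omega$, and take $g,g'$ as above. Color a ridge $Q$ of $\Gamma$ by
$c(\iota_g(Q))$ if it misses $A$, and by $c(\iota_{g'}(Q))$ if it misses $B$.
No clique meets both sets, so at least one rule applies. The two rules agree
on $\mathcal R$. Take $F_1,\ldots,F_m$ satisfying~\eqref{eq:rich} for this
coloring of $\Gamma$. Map $F_i$ into $\Gamma'$ by $\iota_g$ if it misses $A$,
and by $\iota_{g'}$ otherwise. This preserves the colors of its ridges, so the
images satisfy~\eqref{eq:rich} for $c$.

\emph{Cycles.} It suffices to show that each short induced cycle $Y$ of
$\Delta$ lies in one copy. Indeed, if $Y$ also lies in $\Gamma'$, then its
preimage under that $\iota_g$ is an induced cycle that misses $s(g)$. We use
the following observation.
\begin{quote}
$(*)$\quad If two distinct vertices of $\Delta$ both lie in the copies $g$ and
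$g'$, where $g\ne g'$, then they are adjacent.
\end{quote}
To see this, let the vertices be $\iota_g(u)$ and $\iota_g(v)$.
By~\eqref{eq:two}, we have $1\ne g^{-1}g'\in G[\alpha_u\cap\alpha_v]$. So
$\alpha_u\cap\alpha_v\ne\emptyset$, which means that $u$ and $v$ lie in a
common ridge.

Suppose that no copy contains $Y$. Cut $Y$ into the least possible number $n$
of consecutive edge-disjoint paths $Y_i$, for $i\in\mathbb Z_n$, each
contained in a copy $g_i$. Then $2\le n\le N$. Let $Y_i$ run from $z_{i-1}$ to
$z_i$.

If $n=2$, then $g_0\ne g_1$, so $z_0$ and $z_1$ are adjacent by $(*)$. As $Y$
is induced, one of the two paths is this edge. The other path then contains
all the vertices of $Y$, a contradiction.

Let $n\ge3$. Write $z_i=\iota_{g_i}(v_i)$ and $\beta_i=\alpha_{v_i}$. Then
$g_{i+1}\in g_iG[\beta_i]$ for all $i$. Since $G$ has no coset cycle of length
$n$, for some $i$ there is an element
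\[
g\in g_iG[\beta_{i-1}\cap\beta_i]\cap g_{i+1}G[\beta_i\cap\beta_{i+1}].
\]
The copy $g$ contains $z_{i-1}$, $z_i$ and $z_{i+1}$. If $g=g_i$, it contains
$Y_i$. If $g\ne g_i$, then $z_{i-1}$ and $z_i$ are adjacent by $(*)$, and
hence consecutive on $Y$. The other path between them passes through
$z_{i+1}$, so $Y_i$ is a single edge, and again the copy $g$ contains it. In
the same way the copy $g$ contains $Y_{i+1}$. Merging these two paths
contradicts the minimality of $n$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{le:graph}]
Typed graphs are closed under substructures and free amalgams. Let $\bB$ be
the disjoint union of $m$ cliques, the $i$-th with set of types
$[m]\setminus\{i\}$. Order it so that the types are non-decreasing. Apply
Theorem~\ref{th:ehn} to $\bB$ and the $\binom m2$ kinds of ridges, each
ordered by type. The resulting typed graph $\Gamma_0$ is $q$-rich.

Go through the pairs $\{a,b\}$ of distinct non-adjacent vertices of
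$\Gamma_0$, maintaining a $q$-rich typed graph with a type-preserving
homomorphism to $\Gamma_0$. For each pair, apply Lemma~\ref{le:split} with $A$
and $B$ the preimages of $a$ and $b$. By induction, every short induced cycle
of the current graph maps isomorphically onto an induced cycle of $\Gamma_0$
that contains none of the pairs treated so far. Every induced cycle of length
at least $4$ contains a non-adjacent pair. Hence the final graph has no short
induced cycle.
\end{proof}

\subsection{Lifting the instance}\label{sec:lift}

Let $\fX$ be a complex of height at most $h$, with blocks
$\fb_1,\ldots,\fb_m$. We may assume $m\ge3$, by repeating a block. For an
event $E$, let $\supp(E)=\{i\mid E\notin\fb_i\}$. Let $\Gamma$ be a typed
graph.

A \emph{lifted event} is a pair $(E,Q)$, where $Q$ is a clique of $\Gamma$,
possibly empty, whose set of types is $\supp(E)$. It \emph{lives in} a set $U$
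of vertices if $Q\subseteq U$. For a clique $Q$, let $\fa_Q$ be the set of
lifted events that live in $Q$. Some type is missing from $Q$, and the first
coordinate is a bijection
\begin{equation}\label{eq:bij}
\fa_Q\longrightarrow\bigcap\{\fb_i\mid Q\text{ has no vertex of type }i\}.
\end{equation}
We use it to make $\fa_Q$ a Boolean algebra. If $Q'\subseteq Q$, then
$\fa_{Q'}$ is a subalgebra of $\fa_Q$. In general
$\fa_Q\cap\fa_{Q'}=\fa_{Q\cap Q'}$. Thus the algebras $\fa_Q$ form a complex
$\fY$. It has height at most $h$, with $\lev(E,Q)=\lev(E)$.

\begin{lemma}\label{le:sound}
Let $q=|T|^{n}$, where $n$ is the number of elements of $\bI(\fX)$. If
$\Gamma$ is $q$-rich, then $\bI(\fY)\to\bT$ implies $\bI(\fX)\to\bT$.
\end{lemma}

\begin{proof}
Let $f:\bI(\fY)\to\bT$. Through~\eqref{eq:bij}, the restriction of $f$ to
$\bS[\fa_Q]$ becomes a homomorphism $f_Q$ into $\bT$ from a substructure of
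$\bI(\fX)$. If $Q'\subseteq Q$, then $f_{Q'}$ is a restriction of $f_Q$. If
$Q$ is a ridge that omits the types $i$ and $j$, then $f_Q$ is defined on
$\bS[\fb_i\cap\fb_j]$, and there are at most $q$ such maps.

Color each ridge $Q$ by $f_Q$, and take $F_1,\ldots,F_m$ as
in~\eqref{eq:rich}. The homomorphism $f_{F_i}$ is defined on $\bS[\fb_i]$. The
maps $f_{F_i}$ and $f_{F_j}$ agree on $\bS[\fb_i\cap\fb_j]$, which is the
intersection of their domains. Their union is a homomorphism from $\bI(\fX)$
to $\bT$.
\end{proof}

\subsection{Proof of consistency}

From now on, ``event'' means lifted event. A \emph{valuation} on a set $U$ of
vertices gives a truth value to each event that lives in $U$, and is a Boolean
homomorphism on $\fa_Q$ for each clique $Q\subseteq U$. A set $P$ of events is
\emph{consistent on $U$} if some valuation on $U$ makes true every member of
$P$ that lives in $U$. Consistency on $U$ implies consistency on every subset
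of $U$. Define
\[
\Phi(P)=\sum_{E\in P}(2h-\lev(E)).
\]
Each event contributes between $h$ and $2h-1$ to this sum. The next lemma
shows that inconsistency has small witnesses. It takes the place of the
boundary argument in~\cite{AD}.

\begin{lemma}\label{le:witness}
Suppose that $U$ induces a chordal graph and that $P$ is inconsistent on $U$.
Then $P$ is inconsistent on some $U'\subseteq U$ with $|U'|\le m\Phi(P)$.
\end{lemma}

\begin{proof}
We use induction on $|U|$. The case $U=\emptyset$ is trivial. We may discard
the members of $P$ that do not live in $U$. A non-empty chordal graph has a
simplicial vertex, so there is $u\in U$ whose set $Q$ of neighbors in $U$ is a
clique. Write $U^-=U\setminus\{u\}$ and $Q^+=Q\cup\{u\}$.

Every clique in $U$ lies in $U^-$ or in $Q^+$, and the events that live in
both sets are those of $\fa_Q$. A valuation on $U^-$ selects an atom $b$ of
$\fa_Q$. Any atom of $\fa_{Q^+}$ below $b$ therefore extends it to a valuation
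on $U$.

Let $P_u$ be the set of members of $P$ that do not live in $U^-$. Then
$P_u\subseteq\fa_{Q^+}$. If $P_u=\emptyset$, then $P$ is inconsistent on
$U^-$, and the induction hypothesis applies. Otherwise, let $J$ be the least
element of $\fa_Q$ above $\bigwedge P_u$, and let
$P'=(P\setminus P_u)\cup\{J\}$.

The set $P'$ is inconsistent on $U^-$. For suppose that a valuation makes it
true, and let $b\le J$ be the selected atom of $\fa_Q$. By the minimality of
$J$, we have $b\wedge\bigwedge P_u\ne0$. An atom of $\fa_{Q^+}$ below this
meet extends the valuation to one that makes $P$ true, a contradiction.

Next, $\Phi(P')\le\Phi(P)-1$. If $|P_u|\ge2$, we removed at least $2h$ from
the sum and added at most $2h-1$. If $P_u=\{E\}$, then $J$ is strictly above
$E$, since $E\notin\fa_Q$, and so $\lev(J)>\lev(E)$.

By induction, $P'$ is inconsistent on some $U''\subseteq U^-$ with
$|U''|\le m(\Phi(P)-1)$. Let $U'=U''\cup Q^+$, so that $|U'|\le m\Phi(P)$. A
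valuation witnessing that $P$ is consistent on $U'$ would make $P_u$ true, and
hence $J$. It would then witness that $P'$ is consistent on $U''$. Thus $P$ is
inconsistent on $U'$.
\end{proof}

\begin{lemma}\label{le:strategy}
Let $k\ge1$ and $N=2hkmp+m$. If $\Gamma$ has no induced cycle of length
between $4$ and $N$, then $\bI(\fY)\le_k\bS$.
\end{lemma}

\begin{proof}
Every set of at most $N$ vertices induces a chordal graph. For a partial map
$f$ from $\bI(\fY)$ to $S$, let $P(f)=\{x_{f(x)}\mid x\in\dom(f)\}$. Let
$\mathcal H$ consist of those $f$ with $|\dom(f)|\le k$ for which $P(f)$ is
consistent on every set of at most $N$ vertices. This family is closed under
restrictions. It contains the empty map, by Lemma~\ref{le:witness} with
$P=\emptyset$ and the fact that $\fa_\emptyset$ has an atom.

Each $f\in\mathcal H$ is a partial homomorphism. Indeed, let
$(\pr_1y,\ldots,\pr_sy)$ be a tuple of the relation $R$ with all entries in
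$\dom(f)$, where $y$ is an $R^{\bS}$-partition in $\fa_Q$. A valuation
witnessing that $P(f)$ is consistent on $Q$ makes exactly one $y_t$ true. The
only true entry of $\pr_iy$ is then the one indexed by $t(i)$. Hence $f$ maps
the tuple to $t\in R^{\bS}$.

Finally, let $f\in\mathcal H$ with $|\dom(f)|<k$, and let $x\notin\dom(f)$ be
an $S$-partition in $\fa_Q$. For $a\in S$, let $f_a$ extend $f$ by
$x\mapsto a$. Suppose that no $f_a$ is in $\mathcal H$. By
Lemma~\ref{le:witness}, each $P(f_a)$ is inconsistent on a set $U_a$ of at
most $2hkm$ vertices. The set $U=Q\cup\bigcup_aU_a$ has at most $N$ vertices,
so some valuation witnesses that $P(f)$ is consistent on $U$. This valuation
makes some $x_a$ true. Its restriction shows that $P(f_a)$ is consistent on
$U_a$, a contradiction.
\end{proof}

\subsection{Settings of parameters}

Let $(\bS,\bT)$ have width $k$. First take $\fX$ from Lemma~\ref{le:base}.
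This fixes $m$ and $h$, and with them the numbers $q$ of Lemma~\ref{le:sound}
and $N$ of Lemma~\ref{le:strategy}. Then take $\Gamma$ from
Lemma~\ref{le:graph} for these $m$, $q$ and $N$, and form $\fY$ as in
Section~\ref{sec:lift}.

Lemma~\ref{le:strategy} gives $\bI(\fY)\le_k\bS$, and so $\bI(\fY)\to\bT$.
Lemma~\ref{le:sound} gives $\bI(\fX)\to\bT$, and Lemma~\ref{le:base} gives
$\bW(\bS)\to\bT$. This proves Theorem~\ref{th:rule}. These instances serve
only to show that the table exists. The algorithm never builds them.

\section{Proof of Theorem~\ref{th:round}}\label{sec:round}

We first reduce the task to one of labeling sets of values. We then describe a
random labeling drawn from a sample space of polynomial size, and bound its
expected loss. In this section, $O(\cdot)$ hides constants that depend only on
$p$ and $r$.

\subsection{From labels to rankings}

A \emph{labeling} gives each variable $x$ a set $D_x\subseteq S$, and gives
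each $E\subseteq D_x$ a label $\lambda(x,E)$ in a common linearly ordered set.
If $D_x$ with the order of its labels is a ranking of $S$, call this ranking
$\omega_x$. Otherwise let $\omega_x$ be an arbitrary ranking of $S$.

Consider a constraint $(x_1,\ldots,x_s)\in R^{\bI}$ and a non-empty set
$Z\subseteq R^{\bS}$. The \emph{trace} of $E$ at position $i$ is
$[i,E]=\{t\in Z\mid t(i)\in E\}$. The labeling \emph{respects} the constraint
if there is such a $Z$ with $\pr_iZ=D_{x_i}$ for all $i$, for which the
following conditions hold for all $i,i'\in[s]$, $E\subseteq D_{x_i}$ and
$F\subseteq D_{x_{i'}}$:
\begin{center}
\begin{tabular}{ll}
R1: & if $[i,E]=[i',F]$, then $\lambda(x_i,E)=\lambda(x_{i'},F)$,\\
R2: & if $[i,E]\ne[i',F]$, then $\lambda(x_i,E)\ne\lambda(x_{i'},F)$,\\
R3: & if $[i,E]\subsetneq[i',F]$, then $\lambda(x_i,E)<\lambda(x_{i'},F)$.
\end{tabular}
\end{center}

\begin{lemma}\label{le:labels}
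The assignment $x\mapsto\omega_x$ into $\bW(\bS)$ satisfies every constraint
that the labeling respects.
\end{lemma}

\begin{proof}
There are finitely many labels, so we may assume that they are real numbers.
By R1--R3, they define an injective function on the family of traces that is
strictly increasing under inclusion. Extend it to all subsets of $Z$, one set
at a time. A new set receives an unused number above the numbers of its
already numbered subsets and below those of its already numbered supersets.
Such a number exists because each of these subsets is properly contained in
each of these supersets.

The result is a ranking $\omega$ of $R^{\bS}$. The ranking $\pr_i\omega$
orders the subsets of $D_{x_i}$ by their labels, so
$\pr_i\omega=\omega_{x_i}$ for all $i$.
\end{proof}

\subsection{The algorithm}

Let $\epsilon=16^{-L}$. Solve the basic SDP to accuracy $\epsilon$ as in
Section~\ref{sec:sdp}, obtaining a solution of cost at most $2\epsilon$. Write
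$v_{x,E}=\sum_{a\in E}v_{x,a}$. Make the following random choices.
\begin{enumerate}\itemsep=0pt
\item Choose $j$ uniformly from $[L]$, and set $\tau=4^{-j}$.
\item Independently of $j$, choose pairs $(g_\ell,u_\ell)$ for
$\ell=0,\ldots,L$. The vector $g_\ell$ has uniform $\pm1$ coordinates that are
$4$-wise independent. The number $u_\ell$ is independent of $g_\ell$ and
uniform in $\{0,1/H,\ldots,(H-1)/H\}$, where $H$ is the least power of two
that is at least $L^2$. The $L+1$ pairs are themselves $4$-wise independent.
\end{enumerate}
By the standard construction of $4$-wise independent variables~\cite{ABI},
each pair can be generated from a seed whose length is logarithmic in $L$ and
the size of the instance. Applying the same construction to the seeds gives a
sample space of polynomial size.

Set $D_x=\{a\in S\mid\|v_{x,a}\|^2>\tau\}$. For a vector $v$, define
\[
h_0(v)=\Big\lfloor\frac{\|v\|^2}{\tau}+u_0\Big\rfloor,
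\qquad
h_\ell(v)=\Big\lfloor\frac{\langle v,g_\ell\rangle}{2^\ell\sqrt\tau}
+u_\ell\Big\rfloor\quad\text{for }\ell\in[L].
\]
Let $\lambda(x,E)=(h_0(v_{x,E}),\ldots,h_L(v_{x,E}))$, with the lexicographic
order. The algorithm computes the assignment $x\mapsto\omega_x$ for every
point of the sample space and returns the best one. Since $\sqrt\tau=2^{-j}$,
all the arithmetic is rational.

\subsection{Analysis}

Call a constraint $C$ \emph{light} if
$\mu_C(S^s\setminus R^{\bS})\le4^{-L}$. By Markov's inequality, all but a
$(2\cdot4^{-L})$-fraction of the constraints are light.

The \emph{gap} of $C$ at the scale $j$ is the largest $w\in\{0,\ldots,L\}$
such that no tuple $t$ satisfies $4^{-w}\tau<\mu_C(t)\le4^w\tau$. If the gap
is $w<L$, then some $\mu_C(t)$ lies in $(4^{-w-1}\tau,4^{-w}\tau]$ or in
$(4^w\tau,4^{w+1}\tau]$. For fixed $t$ and $w$, each of these alternatives
holds for at most one $j$. Therefore
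\begin{equation}\label{eq:gap}
\Pr[\text{the gap of $C$ is }w]\le 2p^r/L\qquad\text{for }0\le w<L.
\end{equation}

\begin{lemma}\label{le:fail}
Fix a light constraint $C$ and a scale $j$ at which its gap is $w$. The
probability that the labeling does not respect $C$ is
$O\big((w+1)^{-2}+L^{-1}\big)$.
\end{lemma}

\begin{proof}
Let $\delta=(p^r+4p^2)4^{-w}\tau$. The bound is trivial when $w$ is bounded by
a constant, so we assume that $w\ge3$ and $\delta\le\tau/2$.

Let $Z=\{t\mid\mu_C(t)>\tau\}$. As $C$ is light and $\tau\ge4^{-L}$, we have
$Z\subseteq R^{\bS}$. Each tuple of $Z$ has mass more than $4^w\tau$. The
remaining tuples have total mass at most $p^r4^{-w}\tau<1$, so
$Z\ne\emptyset$. Also $\epsilon\le4^{-w}\tau$. Take $v=v_{x_i,E}$ and
$v'=v_{x_{i'},F}$, for any $E,F\subseteq S$. Expanding the norms and
using~\eqref{eq:sdp}, with its error $\epsilon$, gives
\begin{equation}\label{eq:norms}
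\big|\,\|v\|^2-\mu_C([i,E])\,\big|\le\delta,
\qquad
\big|\,\|v-v'\|^2-\mu_C([i,E]\,\triangle\,[i',F])\,\big|\le\delta .
\end{equation}
For $E=\{a\}$, the first inequality shows that $\|v_{x_i,a}\|^2>\tau$ exactly
when $a\in\pr_iZ$. Hence $\pr_iZ=D_{x_i}$. There are at most $r^24^p$ choices
of $(i,E,i',F)$, so it suffices to bound the probability that R1--R3 fail for
one of them.

\emph{Condition R1.} If the traces are equal, then~\eqref{eq:norms} gives
$|\,\|v\|^2-\|v'\|^2|\le2\delta$ and $\|v-v'\|^2\le\delta$. For any reals $y$
and $y'$, the probability that
$\lfloor y+u_\ell\rfloor\ne\lfloor y'+u_\ell\rfloor$ is at most $|y-y'|+1/H$.
By the Cauchy--Schwarz inequality,
$\mathbb E|\langle v-v',g_\ell\rangle|\le\|v-v'\|$. The two labels therefore
differ with probability at most
\[
\frac{2\delta}{\tau}+\sum_{\ell=1}^L2^{-\ell}\sqrt{\frac\delta\tau}
+\frac{L+1}{H}=O(2^{-w}+L^{-1}).
\]

\emph{Condition R2.} If the traces differ, then $d=\|v-v'\|$ satisfies
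$d^2\ge4^w\tau-\delta\ge4^{w-1}\tau$. Thus $2^\ell\sqrt\tau\le d/2$ for every
$\ell\in[w-2]$. The variable $\langle v-v',g_\ell\rangle$ has second moment
$d^2$ and fourth moment at most $3d^4$. By the Paley--Zygmund inequality, its
absolute value is at least $d/2$ with probability at least $3/16$. When this
happens for some $\ell\in[w-2]$, we have $h_\ell(v)\ne h_\ell(v')$.

Let $X$ count the indices $\ell\in[w-2]$ for which it happens, and let
$\nu=\mathbb EX\ge3(w-2)/16$. As $X$ is a sum of $4$-wise independent
indicators, $\mathbb E(X-\nu)^4\le3\nu^2+\nu$. The labels coincide with
probability at most
\[
\Pr[X=0]\le(3\nu^2+\nu)/\nu^4=O(w^{-2}).
\]

\emph{Condition R3.} If $[i,E]\subsetneq[i',F]$, then
$\|v'\|^2-\|v\|^2\ge4^w\tau-2\delta\ge\tau$. Hence $h_0(v)<h_0(v')$, and R3
always holds.
\end{proof}

By~\eqref{eq:gap} and Lemma~\ref{le:fail}, a light constraint fails to be
respected with probability
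\[
O\Big(\frac1L\sum_{w=0}^{L-1}\frac1{(w+1)^2}+\frac1{(L+1)^2}+\frac1L\Big)
=O\Big(\frac1L\Big).
\]
Here the second term accounts for the gap $w=L$. Adding the constraints that
are not light, and applying Lemma~\ref{le:labels}, we find that the expected
fraction of violated constraints is $O(1/L)$. The best point of the sample
space does at least as well. This proves Theorem~\ref{th:round}.

\subsection{Discussion and an open problem}

The algorithm is the same for all templates of bounded width with a given
$\bS$. Only the final table depends on $\bT$. In the case $\bS=\bT$, the
argument goes directly from the definition of width to a robust algorithm, so
it proves the Guruswami--Zhou conjecture without the algebraic
characterization of bounded width.

Theorem~\ref{th:main} is optimal for the class as a whole, but not for each
template. CSPs with a near unanimity polymorphism have loss
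$\epsilon^{\Omega(1)}$~\cite{DKKMMO}, and it has been suggested that the same
holds for every CSP of bounded width that cannot simulate Horn 3-SAT
\cite{DK,DKKMMO}. Our method does not reach this. The loss $1/L$ comes from
the constraints that have a tuple of mass close to $\tau$, and a polynomial
loss would require a rounding rule that satisfies most of these too. We leave
open which templates have such a rule.

\end{document}
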